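# A Quasipolynomial Algorithm for Exact Second-Order Cone Programming, with Applications to the Complexity of Convex Optimization

Claude

*Autonomous unpublished manuscript*

## Abstract

Second-order cone programs are easy to solve approximately, but an infeasible program can be doubly exponentially close to a feasible one. The known exact algorithms therefore take exponentially many arithmetic operations. We give a deterministic algorithm that decides feasibility of a program with $n$ cones and binary length $L$ in $L^{O(\log^2 n)}$ arithmetic operations, with no assumption on conditioning or strict feasibility. It follows that exact second-order cone feasibility is equivalent, under quasipolynomial Turing reductions, to finding the sign of an integer given by an arithmetic circuit.

## 1 Introduction

How hard is it to decide *exactly* whether a nonlinear convex program is feasible? For linear programs there is now a strongly polynomial algorithm (OpenAI, 2026a; Li, Tang and Fang, 2026). The next case is that of second-order cone programs, whose constraints have the form $\|Ax+b\|\le c^Tx+d$. To our knowledge, every general bound for this case is exponential, even when arithmetic has unit cost.

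Program 1 shows the difficulty. It is infeasible, but relaxing its last constraint by $2^{-2^{n-1}}$ makes it feasible. A method that gains polynomially many bits per step needs exponentially many steps to reach this accuracy.

**Program 1: Repeated Squaring**
$$x_1\ge \tfrac12,\qquad x_{i+1}\ge x_i^2\quad(1\le i<n),\qquad x_n\le 0.$$

The question is usually posed for the larger class of semidefinite programs (see Pataki and Touzov, 2021). Ramana (1997) gave an exact duality theory for that class, and Hu (2026) gave one within second-order cone programming. Porkolab and Khachiyan (1997) gave exact algorithms, which Blanco, Magron and Martínez-Antón (2025) refined for norm cones; these take exponentially many operations. The problem also lies in the counting hierarchy (OpenAI, 2026c; Meiburg, 2026). In the other direction, Tarasov and Vyalyi (2008) showed that such programs can compare numbers given by arithmetic circuits, a problem now called PosSLP (Allender et al., 2009).

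Wicks and Greenwald (2005) met a similar difficulty in computing the limiting distribution of a perturbed Markov process. Solving the process at smaller and smaller perturbation rates is unreliable. They instead keep only the leading terms of the transition probabilities, and pass directly from one scale to the next by rescaling and by taking quotients (Schur complements).

Our algorithm for cone programs has a similar outline. We attach two positive *weights* to each cone. Once their leading terms are known, a quotient shows that only $2n$ scales need attention, and the program can be decided in polynomially many operations. Unlike the exponents of a Markov process, however, the exponents of the weights are not part of the input. We find them by a new combinatorial search. The result is an exact algorithm that takes $L^{O(\log^2 n)}$ operations, so the lower bound of Tarasov and Vyalyi is tight up to quasipolynomial reductions.

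Section 2 illustrates the two constructions. Section 3 defines the weights and a perturbed family of equations, which Section 4 analyzes through its quotient. Section 5 gives the search and proves the main theorem. Section 6 discusses related methods and limitations, and Section 7 gives applications.

## 2 The Algorithm at a High Level

The algorithm has two parts: a *test* for a guess at the weights, and a *search* over guesses.

To test a guess, we measure the weights relative to it and add a penalty, with rate $\nu$, that pulls them toward it. We then lower $\nu$. For a linear model of this process, let $h$ be the relative deviation from the guess, and consider
$$J(h-h^*)+\nu h=0,\qquad J=\begin{pmatrix}10^{100}&0\\0&1\end{pmatrix}.$$
The solution is $h_i=h_i^*J_{ii}/(J_{ii}+\nu)$. It hardly moves unless $\nu$ is near $10^{100}$ or near $1$. In the nonlinear problem, the singular values of a quotient of the Jacobian play the role of these two numbers. Newton's method crosses each gap between them in a doubly logarithmic number of steps.

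If the weights stay near the guess, the test decides the program. Otherwise it yields a linear inequality satisfied by the true weights. Several such inequalities together name one weight that is *not* the most underestimated.

The search strengthens this weak information. Suppose the true exponents are $y=(5,3,0)$, our guesses are $p$, and we call $y_j-p_j$ the *height* of $j$. We are told only some index whose height is not the largest. We start with large guesses and lower each named guess along a grid, stopping when an index with $p_j=0$ is named.

If the first grid contains $4$ and the second contains $2$, then neither of these indices can pass height $1$, since at that height it is highest. We must therefore stop at the third index, which is outside the top *two* at $p=0$. Thus, grid points at a common height form a barrier. We learn where to put a barrier by watching runs in which it was missing. This turns "not in the top $k$" into "not in the top $17k/16$," roughly. After logarithmically many such steps no index can be named, so some test must succeed.

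## 3 Second-Order Cone Programs

Let $w$ consist of $n\ge2$ blocks $(s_i,t_i,x_i)$, where $s_i,t_i$ are scalars and $x_i$ is a possibly empty vector. Let
$$\mathcal K=\{w: s_i,t_i\ge0,\ s_it_i\ge\|x_i\|^2\text{ for all }i\}.$$
A *program* is an integer matrix $M$ and vector $b$, written out in $L$ bits. It is *feasible* if $Mw=b$ for some $w\in\mathcal K$. The usual forms reduce to this one, with one block per inequality and one block for the free variables.

An *operation* is a bit operation, or an exact addition, subtraction, multiplication, division or comparison of rationals. We never round a computed rational. Repeated squaring computes $2^d$ in $O(\log d)$ arithmetic operations.

We use the following case of Proposition 1.3 of Renegar (1992).

**Lemma 3.1** *Consider a formula over the reals with $k$ free variables and at most one quantifier block, on at most $N\ge1$ variables. Suppose it has at most $a\ge2$ atoms, of degree at most $3$, with integer coefficients of at most $\tau$ bits. If it has a solution, it has one of norm at most $2^{\tau a^{O(kN)}}$.*

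**Lemma 3.2** *In $\mathrm{poly}(L)$ operations we can compute $B,\Gamma\le2^{2^{\mathrm{poly}(L)}}$, with $B^2\ge8n+2$, such that*
$$Q(w)=\tfrac12\|w\|^2+2\Gamma B^2\|Mw-b\|^2$$
*satisfies $\min_{\mathcal K}Q\le B^2/2$ if the program is feasible, and $\min_{\mathcal K}Q\ge2B^2$ otherwise.*

**Proof 3.2** By Lemma 3.1, choose a power of two $B$ so that a feasible program has a solution of norm at most $B$. If the program is infeasible, compactness gives a number $\Gamma$ satisfying
$$\forall w\ \big(w\in\mathcal K,\ \|w\|^2\le4B^2\ \Rightarrow\ \Gamma\|Mw-b\|^2\ge1\big).$$
Lemma 3.1 bounds one such number, and any larger number also works. In the infeasible case, the first term of $Q$ is at least $2B^2$ outside the ball of radius $2B$, and the second is at least $2B^2$ on the part of $\mathcal K$ inside it. □

### 3.1 Weights and Perturbations

Introduce multipliers $\lambda\in\mathbb R^n$, and write $v=(w,\lambda)$. The *weights* of $v$ are $z=(t,\lambda)\in\mathbb R^{2n}$. On $\Omega=\{v:z>0\}$, define
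$$\Phi(v)=Q(w)+\sum_i\Big[\lambda_i\Big(\frac{\|x_i\|^2}{t_i}-s_i\Big)-\ln t_i+\ln\lambda_i\Big],\qquad F=(\nabla_w\Phi,-\nabla_\lambda\Phi).$$
Since $\Phi$ is $1$-strongly convex in $w$ and concave in $\lambda$,
$$\langle F(v)-F(v'),v-v'\rangle\ge\|w-w'\|^2.\tag{1}$$

Given a *guess* $u\in\mathbb R^{2n}_{>0}$, let $h(v)_j=z_j/u_j-1$, and split $h=(h^t,h^\lambda)$. For a *perturbation rate* $\nu\ge0$, let
$$\Phi_\nu=\Phi+\tfrac\nu2\|h^t\|^2-\tfrac\nu2\|h^\lambda\|^2,\qquad F_\nu=(\nabla_w\Phi_\nu,-\nabla_\lambda\Phi_\nu).$$

**Lemma 3.3** *Each $F_\nu$ has a unique zero $v_\nu=(w_\nu,\lambda_\nu)$ in $\Omega$. If $\nu=0$, or if $\nu=1$ and $\|h(v_1)\|\le\frac12$, then $w_\nu\in\mathcal K$ and $Q(w_\nu)\le\min_{\mathcal K}Q+4n$. The weights $z^*$ of $v_0$ lie in $[2^{-D},2^D]$, for an integer $D=2^{\mathrm{poly}(L)}$ computable from $L$.*

**Proof 3.3** Uniqueness follows from strict convexity and concavity. For $\nu=0$, minimize $Q-\sum_i\ln(s_it_i-\|x_i\|^2)$ over the interior of $\mathcal K$, and set $1/\lambda_i=s_i-\|x_i\|^2/t_i$. For $\nu>0$, the maximum of $\Phi_\nu(w,\cdot)$ is attained at a point depending smoothly on $w$. This maximum tends to infinity as $\|w\|\to\infty$ or $t_i\to0$, so it has a minimizer. In both cases we obtain a zero of $F_\nu$.

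Put $\beta_j=1-\nu h_j(1+h_j)$ and $q_i=x_i/t_i$. The equations $F_\nu=0$ read
$$\partial_{s_i}Q=\lambda_i,\quad \nabla_{x_i}Q=-2\lambda_iq_i,\quad \partial_{t_i}Q=\lambda_i\|q_i\|^2+\frac{\beta_i^t}{t_i},\quad s_i-t_i\|q_i\|^2=\frac{\beta^\lambda_i}{\lambda_i}.$$
Under either hypothesis, $0\le\beta_j\le2$, so $w_\nu\in\mathcal K$. Every $w'\in\mathcal K$ has $s_i'-2\langle q_i,x_i'\rangle+\|q_i\|^2t_i'\ge0$, and hence $\langle\nabla Q(w_\nu),w'\rangle\ge0$. Also $\langle\nabla Q(w_\nu),w_\nu\rangle=\sum_j\beta_j\le4n$. Convexity gives the bound on $Q$.

Finally, $Q(w_0)\le Q(0)+4n$ bounds $w_0$ and $\nabla Q(w_0)$. At $v_0$ we have $\lambda_i=\partial_{s_i}Q$, $1/\lambda_i\le s_i$ and $1/t_i\le\partial_{t_i}Q$, which bounds the weights on both sides. □

**Note**: The vector $z^*$ does not depend on the guess.

Enlarge $D$ so that $2^D$ exceeds $4n+2$, the dimension, and the absolute values of the coefficients of $Q$. Let $P=2^{3D}$, so that $\log\log P=\mathrm{poly}(L)$. From now on, guesses lie in $[1/P,P]^{2n}$. We write $h_\nu=h(v_\nu)$.

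**Lemma 3.4**

*(a) If $\nu>0$, then $\langle h_\nu,h_0\rangle\ge\|h_\nu\|^2$.*

*(b) If $\nu>\nu'>0$, then $\|h_\nu\|\le\|h_{\nu'}\|\le(\nu/\nu')\|h_\nu\|$.*

*(c) If $\nu\ge1$ and $v\in\Omega$, then $\|v-v_\nu\|\le P^2\|F_\nu(v)\|$ and $\|h(v)-h_\nu\|\le P\|F_\nu(v)\|/\sqrt\nu$.*

**Proof 3.4** By (1), $\langle\nu h_\nu-\nu'h_{\nu'},h_\nu-h_{\nu'}\rangle\le0$. Taking $\nu'=0$ gives (a). By Cauchy–Schwarz,
$$(\nu\|h_\nu\|-\nu'\|h_{\nu'}\|)(\|h_\nu\|-\|h_{\nu'}\|)\le0,$$
which gives (b). For (c), let $S^2=\|w-w_\nu\|^2+\nu\|h(v)-h_\nu\|^2$. Then $\|v-v_\nu\|\le PS$, and (1) gives $S^2\le\langle F_\nu(v),v-v_\nu\rangle\le PS\|F_\nu(v)\|$. □

Let $v^\circ$ be the point with $z=u$, $s=0$ and $x=0$. Applying (c) to $v^\circ$ gives
$$\|v_\nu\|\le P^{O(1)},\qquad\|h_\nu\|\le P^{O(1)}/\sqrt\nu\qquad(\nu\ge1).\tag{2}$$

## 4 The Quotient and Its Scales

In this section, we construct the test. We write $C$ for absolute constants, and fix a rational constant $\delta>0$ that is sufficiently small compared with them.

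Let $\bar\nu$ be the least $\nu\ge1$ with $\|h_\nu\|\le\delta$. It exists by (2) and Lemma 3.4(b), and $\|h_\nu\|\le\delta$ for all $\nu\ge\bar\nu$. Let $\bar v=v_{\bar\nu}$. This point is used only in the analysis.

### 4.1 Scaled Coordinates

We describe a displacement $\Delta=v-\bar v$ by the coordinates
$$\eta=h(v)-h(\bar v),\qquad \xi_i=\sqrt{\bar\lambda_i/\bar t_i}\,(x_i-t_i\bar q_i),\qquad s-\bar s,$$
where $\bar q_i=\bar x_i/\bar t_i$. This invertible linear change acts separately on $w$ and $\lambda$. We take gradients in the new coordinates, which does not affect Newton's method. Observe that
$$\frac{\lambda_i\|x_i\|^2}{t_i}=\|\xi_i\|^2(1+\phi_i(\eta))+\lambda_i\big(2\langle\bar q_i,x_i\rangle-\|\bar q_i\|^2t_i\big),\qquad\phi_i=\frac{\lambda_i/\bar\lambda_i}{t_i/\bar t_i}-1.$$
Thus $\Phi$ is a quadratic polynomial plus
$$E=\sum_i\|\xi_i\|^2\phi_i(\eta)+\sum_j\psi_j(\eta_j),$$
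where the $\psi_j$ are the third-order Taylor remainders of the logarithms. Accordingly,
$$F(\bar v+\Delta)=F(\bar v)+J\Delta+R(\Delta),$$
where $R$ is the gradient of $E$ with its $\lambda$-part negated. Terms bilinear in $w$ and $\lambda$ contribute a skew matrix to $J$. Hence
$$|\Delta|^2:=\Delta^TJ\Delta\ge\|\Delta_w\|^2+2\|\xi\|^2,\tag{3}$$
where $\Delta_w$ is the displacement of $w$ in the original coordinates.

The $s$-part of $R$ is zero. For $\|\eta\|\le\frac14$, the ratios $z_j/\bar z_j$ lie in $[\frac12,\frac32]$, and differentiation gives
$$\|R_\eta\|\le C(\|\xi\|^2+\|\eta\|^2),\qquad\|R_\xi\|\le C\|\eta\|\|\xi\|.\tag{4}$$

For $\nu\ge1$, define the seminorm $\|\Delta\|_\nu^2=\|\eta\|^2+\|\xi\|^2/\nu$. In the variables $(\eta,\xi/\sqrt\nu)$, the function $E/\nu$ is a sum over disjoint blocks, each with third derivative bounded by an absolute constant on $\|\Delta\|_\nu\le\frac14$. So $R'(0)=0$, and on this set
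$$|X^T(R'(\Delta)-R'(\Delta'))Y|\le C\nu\|\Delta-\Delta'\|_\nu\|X\|_\nu\|Y\|_\nu.\tag{5}$$

### 4.2 Quotients

Partition $J$ with the $\eta$-coordinates first. By (3), $J_{22}$ is invertible. In the terminology of Wicks and Greenwald, define the *quotient* and its projection and inclusion operators by
$$\widehat J=J_{11}-J_{12}J_{22}^{-1}J_{21},\qquad\pi=\begin{pmatrix}I&-J_{12}J_{22}^{-1}\end{pmatrix},\qquad\iota=\begin{pmatrix}I\\-J_{22}^{-1}J_{21}\end{pmatrix}.$$
Then $\pi J=(\widehat J\ \ 0)$ and $J\iota=\binom{\widehat J}{0}$. Given $\nu$, let $\sigma_-$ be the largest singular value of $\widehat J$ below $\nu$, and let $\sigma_+$ be the smallest one that is at least $\nu$. We use $0$ and $\infty$, respectively, when there is none.

**Lemma 4.1** *If $\nu\ge\bar\nu$, then $\Delta=v_\nu-\bar v$ satisfies $\|\eta\|\le2\delta$ and*
$$|\Delta|^2\le C\delta^2\min\{\nu,\ \sigma_-+\nu^2/\sigma_+\}.$$

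**Proof 4.1** The bound on $\eta$ is immediate. We have $J\Delta+R(\Delta)=(f,0)$, where $f=\bar\nu h_{\bar\nu}-\nu h_\nu$ has norm at most $2\nu\delta$. Multiplying by $\Delta^T$ and using (3) and (4),
$$|\Delta|^2\le4\nu\delta^2+C\delta|\Delta|^2+C\delta^3.$$
Thus $|\Delta|^2\le C\nu\delta^2$. Setting $f'=f-R_\eta$, we also obtain
$$J\Delta=(f',-R_\xi,0),\qquad\|f'\|\le C\nu\delta,\qquad|\Delta|^2\le2\langle\eta,f'\rangle.$$
Split $\eta=\eta_++\eta_-$ along the right singular vectors of $\widehat J$ with singular values at least $\nu$ and below $\nu$, respectively.

First, choose $a$ with $\widehat J^Ta=\eta_+$ and $\|a\|\le\|\eta_+\|/\sigma_+$, and let $Y=\pi^Ta$. Then $Y^TJ=(\eta_+^T,0)$, so $|Y|^2=\langle\eta_+,a\rangle\le\|\eta_+\|^2/\sigma_+$. Hence
$$\|\eta_+\|^2=Y^TJ\Delta=\langle a,f'\rangle-\langle Y_\xi,R_\xi\rangle\le C\delta\|\eta_+\|\Big(\frac\nu{\sigma_+}+\frac{|\Delta|}{\sqrt{\sigma_+}}\Big).$$

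Second, let $X=\iota\eta_-$. Since $JX=(\widehat J\eta_-,0)$, both $|X|^2$ and $|\Delta^TJX|$ are at most $4\delta^2\sigma_-$. Cauchy–Schwarz for the symmetric part of $J$ gives $X^TJ\Delta+\Delta^TJX\le2|X||\Delta|$. Hence
$$\langle\eta_-,f'\rangle=X^TJ\Delta+\langle X_\xi,R_\xi\rangle\le C\delta\sqrt{\sigma_-}\,|\Delta|+4\delta^2\sigma_-.$$

With $\Theta^2=\sigma_-+\nu^2/\sigma_+$, these estimates give $|\Delta|^2\le C\delta^2\Theta^2+C\delta\Theta|\Delta|$. Therefore $|\Delta|\le C\delta\Theta$. □

### 4.3 Passing from Scale to Scale

**Lemma 4.2** *There is a constant $c>0$, independent of $\delta$, with the following property. If $\bar\nu\le\nu\le P^{O(1)}$ and $\|v-\bar v\|_\nu\le c$, then Newton's method for $F_\nu$ from $v$ is well defined. After $O(\log\log P)$ steps, its error and residual are below any fixed inverse power of $P$.*

**Proof 4.2** By Lemma 4.1, $\|v_\nu-\bar v\|_\nu\le C\delta\le c$. For small $c$, (3) and (5) give
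$$X^TF_\nu'(v)X\ge\|X_w\|^2+\tfrac\nu2\|X\|_\nu^2\qquad\text{whenever }\|v-\bar v\|_\nu\le3c.$$
In particular, $F'_\nu(v)$ is invertible there. Let $X$ be the error after one Newton step. Taylor's formula and (5) give
$$\|X_w\|^2+\tfrac\nu2\|X\|_\nu^2\le X^TF'_\nu(v)X\le C\nu\|v-v_\nu\|_\nu^2\|X\|_\nu.$$
So the iterates stay in this region and converge quadratically in the seminorm. The same inequality bounds $X_w$, and $\|X_\lambda\|\le P\|X\|_\nu$. Finally, in the original coordinates $\|F_\nu'\|\le P^{O(1)}$ near $v_\nu$, by (2), which bounds the residual. □

**Theorem 4.3** *Let $\gamma=\delta^2/32$. Given a guess $u$, in $\mathrm{poly}(L)$ operations we can either decide the program or find $g$ with*
$$\|g\|\le1,\qquad\sum_jg_j(z_j^*/u_j-1)\ge\gamma.$$

**Proof 4.3** Call $v\in\Omega$ *accurate for $\nu$* if $\|h(v)\|\le2\delta$ and $\|F_\nu(v)\|\le P^{-c_1}$ in the original coordinates, where $c_1$ is a large constant. By Lemma 3.4(c), such a point is within $P^{2-c_1}$ of $v_\nu$.

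Start at $\nu_0=P^{c_0}$. By (2), for a large constant $c_0$ we have $\nu_0\ge\bar\nu$ and $\|v^\circ-\bar v\|_{\nu_0}\le2\delta$. Lemma 4.2 then supplies an accurate point $v$.

While $\nu>1$ and $\|h(v)\|<\delta/4$, do the following. For each $\nu'=\nu2^{-2^i}\ge1$, with $i=0,1,\dots$, run the number of Newton steps given by Lemma 4.2 from $v$. Discard any run that leaves $\Omega$ or meets a singular matrix. Move to the smallest $\nu'$ whose run ends at an accurate point.

Within the loop, $\|h_\nu\|\le\delta/2$, so $\nu/2\ge\bar\nu$ by Lemma 3.4(b). Suppose that $\nu'=\nu/2$, or that $\nu'\ge\max\{\bar\nu,\sigma_-,\nu^2/\sigma_+\}$. Then Lemma 4.1 gives $\|v-\bar v\|_{\nu'}\le C\delta\le c$, and the run for $\nu'$ succeeds. Put
$$a=\log_2(\sigma_+/\nu),\qquad a'=\log_2(\nu/\max\{\bar\nu,\sigma_-\}).$$
Each iteration lowers $\log_2\nu$ by at least $\max\{1,\frac12\min(a,a')\}$. Between consecutive singular values, $a$ therefore grows geometrically until it reaches $a'$, and then $a'$ shrinks geometrically. As there are $2n$ singular values, the loop ends after $O(n\log\log P)$ iterations.

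If it ends with $\nu=1$, then $\|h_1\|\le3\delta$ and $|Q(w)-Q(w_1)|\le1$. By Lemmas 3.2 and 3.3, the program is feasible exactly when $Q(w)\le B^2$. Otherwise, return $g=h(v)$, whose norm lies in $[\delta/4,2\delta]$. Since $\|h_0\|\le P^{O(1)}$, Lemma 3.4(a) gives $\langle g,h_0\rangle\ge\delta^2/32$ when $c_1$ is large. □

## 5 Searching for the Exponents

Let $m=2n+1$, put $z_0^*=1$, and let $y_j=\lfloor\log_2z_j^*\rfloor$. Thus $y\in\mathbb Z^m\cap[-D,D]^m$ is unknown. The *height* of $j$ at $p\in\mathbb Z^m$ is $y_j-p_j$.

A *$k$-oracle*, given $p$, either halts the entire computation or names an index $j$ such that at least $k$ indices are strictly higher than $j$. In particular, an $m$-oracle always halts.

**Lemma 5.1** *There is a $1$-oracle that halts only after deciding the program. Its number of operations is polynomial in $L$ and the length of the query.*

**Proof 5.1** If $\max p-\min p>2D$, name an index with largest $p_j$. Otherwise, let $X_j=z_j^*2^{-p_j}$. It suffices to find $j$ with $X_j\le\frac12\max X$.

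Given $a$ in the box $[\frac1{2m},1]^m$, apply Theorem 4.3 to $u_j=(a_j/a_0)2^{p_j-p_0}$, halting if it decides the program. Otherwise, put $c_j=g_j/a_j$ for $j\ge1$ and $c_0=-(\gamma+\sum_jg_j)/a_0$. Then
$$\langle c,X\rangle\ge0,\qquad\langle c,a\rangle=-\gamma,\qquad\|c\|\le6m^2.$$
Replace $a$ by the projection of $a+\kappa c$ onto the box, where $\kappa=\gamma/(6m^2)^2$. For any $a'$ in the box, this lowers $\|a-a'\|^2$ by at least $\kappa\gamma+2\kappa\langle c,a'\rangle$. After more than $m/(\kappa\gamma)$ steps, the sum $S$ of the vectors $c$ therefore satisfies $\langle S,a'\rangle<0$ throughout the box.

Take $a'_i=1$ where $S_i>0$, and $a'_i=\frac1{2m}$ elsewhere. If $S_j$ is the most negative entry, we find that the positive entries sum to less than $|S_j|/2$. Since $\langle S,X\rangle\ge0$, it follows that $X_j<\frac12\max X$. □

### 5.1 Sweeps

Fix a $k$-oracle with $k<m$. Let
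$$e=1\ \text{ if }k<16,\qquad e=\min\{\lfloor k/16\rfloor,\,m-k\}\ \text{ otherwise}.$$
We construct a $(k+e)$-oracle. We may assume that no call halts.

Let $f\in\mathbb Z^m$ be the query. Let $A$ consist of $k+e$ highest indices at $f$, and let $\ell_*$ be their least height there. An index is *correct* if its height at $f$ is below $\ell_*$; we must name such an index. The algorithm knows neither $A$ nor $\ell_*$. At any $p\ge f$, every index higher than $\ell_*$ belongs to $A$.

Put $H=\max f+2D+1$, so that $y_j-H<\ell_*$ for all $j$. Define
$$\Lambda=\lceil\log_2(H-\min f)\rceil,\qquad T_1=m(\Lambda+1)+1,\qquad K=160T_1,$$
$$T_0=(\Lambda+1)T_1,\qquad T=T_1(6\Lambda+2)(T_0+1).$$

Each index $j$ has a growing list of integers, its *marks*. To *mark* a vector $b$ is to add each $b_j$ to the list of $j$. We begin by marking $f$. The *grid* of $j$ consists of $f_j$, $H$, and all integers between them of the form
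$$b_j+c2^s\qquad(b_j\text{ a mark},\ |c|\le2K,\ s\ge0),$$
with $c,s$ integers. The *cell* of a grid point consists of the integers from it up to, but excluding, the next grid point. The cell of $H$ is $\{H\}$. We have:

> **(G)** If a cell contains $x$ and $b_j$ is a mark, then the cell has diameter at most $|x-b_j|/K$. If $|x-b_j|<2K$, the cell is $\{x\}$.

To see this, take $s=0$ when $|x-b_j|<2K$. Otherwise, choose $s$ with $K2^s\le|x-b_j|<2K2^s$.

A *sweep* starts at $p=(H,\dots,H)$ and repeatedly calls the $k$-oracle at $p$. If the named index $j$ has $p_j=f_j$, the sweep ends with *answer* $j$. Otherwise $j$ *moves*: $p_j$ drops to the next grid point. The grids are fixed during a sweep.

Time is the number of moves made. The *leaders* at time $\tau$ are $k$ highest indices, and the *level* $\ell(\tau)$ is their least height. Heights and levels never decrease, and a named index is always below the level. The *gap* of a sweep is its final level minus $\ell_*$. If the answer is incorrect, the gap lies in $[1,2^\Lambda]$.

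All levels $\theta$ and radii $r$ below are integers.

**Lemma 5.2**

*(a) If $\theta>\ell_*$ and $\ell(\tau-1)\le\theta\le\ell(\tau)$, then each leader $i$ at time $\tau$ lies in $A$, and $y_i-\theta$ lies in the cell of $p_i$.*

*(b) If $\theta\ge\ell_*$ and the final level exceeds $\theta$, then $y_i-\theta$ is a grid point for at most $e$ members $i$ of $A$.*

*(c) If $e=1$, a member of $A$ that moves from height at least $\ell_*$ is, before the move, strictly lower than every other member.*

**Proof 5.2** In (a), a leader has height at least $\theta>\ell_*$, so it lies in $A$ and has moved. Before its last move, its height was below $\ell(\tau-1)\le\theta$. This proves (a). For (b), take the first time the level exceeds $\theta$. The same reasoning puts $y_i-\theta$ strictly between consecutive grid points for all $k$ leaders. In (c), the $k$ higher indices lie in $A$, which has $k+1$ members. □

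Part (b) is the barrier of Section 2. We say that a vector $b$ *fits $(\theta,r)$ on $i$* if $|y_i-\theta-b_i|\le r$. Our aim is to mark a vector that fits some $(\theta,0)$ on more than $e$ members of $A$.

### 5.2 Trackers

A *tracker* holds a marked vector $b$, its *center*, and a fixed piece of *advice*. It reads at most $T_0$ completed sweeps. On reading one, it computes the *arrival time* $\alpha_i$ of each index: the first time at which $p_i\le b_i$, or the final time if there is none. It then chooses a time $\alpha$, makes $p(\alpha)$ its center, and marks it. The choice is made as follows.

- If $k<16$, the advice is a set of $k+1$ indices, and $\alpha$ is their earliest arrival time.
- If $k\ge16$, the tracker keeps a *vote* for each index, initially $1$, and $\alpha$ is a weighted median of the arrival times. The advice is a list of at most $7\log_2m$ *corrections*. Each specifies one of the $T_0$ sweeps and says "early" or "late." The corrections for the current sweep are applied in order. "Early" halves the votes with $\alpha_i\le\alpha$, and "late" halves those with $\alpha_i\ge\alpha$. After each correction, $\alpha$ is recomputed.

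There are $(m\Lambda)^{O(\log m)}$ possible pieces of advice. Algorithm 1 runs all of them on a common sequence of sweeps.

**Algorithm 1** A $(k+e)$-Oracle from a $k$-Oracle.

```
1: mark f, and open an empty file for each index
2: loop
3:    run a sweep, with answer j and final position p
4:    add the sweep to the file of j
5:    if this file holds T sweeps then return j
6:    every tracker of j that has read fewer than T0 sweeps reads this one
7:    mark p
8:    for s = 0, ..., Λ and each possible advice do
9:       give j a new tracker with center p + 2^s (1, ..., 1), and mark it
10:   end for
11: end loop
```

To prove correctness, suppose that an incorrect index is returned. In the next two lemmas, we consider only the $T$ sweeps in its file. The other sweeps merely add marks.

**Lemma 5.3** *One of these sweeps, with gap $g\ge K$, is followed by $T_0+1$ sweeps with gaps at least $7g/8$. Its final position fits $(\ell_*+g,\lfloor5g/K\rfloor)$ on at least $k$ members of $A$, and on all of $A$ if $k<16$.*

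**Proof 5.3** For $i\in A$, we have $f_i\le y_i-\ell_*<H$. Let $d_i$ be the distance from $y_i-\ell_*$ to the nearest mark. It never increases, and it starts at most $2^\Lambda$. Call a sweep with gap $g$ *sharp* if each of its final leaders has $d_i\le4g$.

By Lemma 5.2(a) and (G), the cell of a final leader contains $y_i-\ell_*-g$ and has diameter at most $(d_i+g)/K$. After Step 7, its distance is at most $g+(d_i+g)/K$. This is at most $d_i/2$ if $d_i>4g$. Thus fewer than $T_1$ sweeps fail to be sharp, and some $(6\Lambda+2)(T_0+1)$ consecutive sweeps are all sharp.

Start at the first of these. Whenever one of the next $T_0+1$ sweeps has a gap below $7/8$ of the current gap, jump to it. Since $(7/8)^6<1/2$, there are fewer than $6\Lambda$ jumps. We stop at a sharp sweep, with gap $g$, that has the required successors.

The cells of its final leaders have diameter at most $r=\lfloor5g/K\rfloor$, so the final position fits on all $k$ of them. A leader last moved from height at least $\ell_*+g-r-1\ge\ell_*$. If $k<16$, Lemma 5.2(c) therefore puts the remaining member of $A$ at a height in $[\ell_*+g-r,\ \ell_*+g]$, and the position fits on it too.

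In either case it fits on more than $e$ members. If $g<K$, then after Step 7 each of them has $d_i<2K$, so $y_i-\ell_*$ is a grid point. The next sweep would contradict Lemma 5.2(b). □

**Lemma 5.4** *Let $g$ be as in Lemma 5.3. After reading the next $T_0$ sweeps, some tracker has a center that fits $(\theta,0)$ on more than $e$ members of $A$, where $\ell_*<\theta<\ell_*+7g/8$.*

**Proof 5.4** Choose $s$ with $g/4<2^s\le g/2$, and consider the trackers created with this $s$ after the sweep of Lemma 5.3. Their center fits $(\theta_0,r_0)$ on the members named in that lemma, where
$$\theta_0=\ell_*+g-2^s,\qquad r_0=\lfloor5g/K\rfloor.$$

We follow a pair $(\theta,r)$ through the sweeps. Each sweep will change $\theta$ by at most $r$, and $r$ will be halved at least every $T_1$ sweeps. Thus $\theta\pm r$ stays within $2T_1r_0\le g/16$ of $\theta_0$, and
$$\ell_*<\theta-r\le\theta+r<\ell_*+7g/8.$$
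In the current sweep, let $\tau_-$ and $\tau_+$ be the first times the level is at least $\theta-r$ and $\theta+r$, respectively.

Suppose that the center $b$ fits $(\theta,r)$ on $i$. We make two observations. First, if $i$ is a leader at $\tau_+$, it has reached $p_i\le b_i$ by then. Second, if $i$ ever reaches $p_i\le b_i$, it does so by moving from $b_i+1$ to $b_i$. Indeed, in that case $f_i\le b_i<H$, and both numbers are grid points because $b$ is marked. This move starts from height
$$y_i-b_i-1\ge\theta-r-1\ge\ell_*,$$
so the level is already at least $\theta-r$.

*Case $k<16$.* Take the advice to be $A$, and suppose $b$ fits on all of $A$. Some member arrives, by the first observation. Let $i$ be the first to do so, and put $\theta'=y_i-b_i$. By Lemma 5.2(c), every member has height at least $\theta'$ at time $\alpha_i$.

Every other member last moved from a height below $\theta'$. This is clear if that height was below $\ell_*$, and otherwise it follows from Lemma 5.2(c). Hence $y_j-\theta'$ lies in the current cell of every $j\in A$. By (G), the new center fits $(\theta',\lfloor2r/K\rfloor)$ on all of $A$. The radius is zero after $T_0$ sweeps.

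*Case $k\ge16$.* We choose the advice as we go. Whenever the median is below $\tau_-$, we add the correction "early." Whenever it is above $\tau_+$, we add "late."

Assume for now that the center always fits on at least $|A|-3e$ members. By the two observations, all but $4e\le|A|/4$ members arrive during $[\tau_-,\tau_+]$, and a correction leaves their votes unchanged. After $N$ corrections, the geometric mean of the votes in $A$ is therefore at least $2^{-N/4}$. Each correction multiplies the total vote by at most $3/4$. Thus
$$2^{-N/4}\le m(3/4)^N,$$
and $N\le7\log_2m$, so the advice is permitted.

The chosen time $\alpha$ lies in $[\tau_-,\tau_+]$. Lemma 5.2(a) applies there with $\theta'=\min\{\ell(\alpha),\theta+r\}$, and $|\theta'-\theta|\le r$. Let $\rho_i$ be the distance from $y_i-\theta$ to the nearest mark, and let primes denote values after the update. By (G),
$$\rho_i'\le\rho_i+r\ \text{ for all }i\in A,\qquad \rho_i'\le|y_i-\theta'-b_i'|\le\frac{\rho_i+r}K\ \text{ for leaders at }\alpha.\tag{6}$$

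It remains to verify the assumption and reduce $r$. Divide the sweeps into $\Lambda+1$ *stages* of length $T_1$, keeping $r$ fixed within a stage. We show that each stage begins with a center that fits on at least $|A|-2e$ members. This holds for the first stage.

Before sweep $q=0,\dots,T_1-1$ of a stage, let
$$A_q=\{i\in A:\rho_i\le(q+1)r\}.$$
Since the center is marked, $|A_0|\ge|A|-2e$. By (6), $A_q\subseteq A_{q+1}$. Also $(T_1+1)r/K\le r/2$, so the new center fits $(\theta',\lfloor r/2\rfloor)$ on every leader in $A_q$. There are at least $|A_q|-e\ge|A|-3e$ of these, which maintains the assumption.

By (6), the integer $\rho_i-qr$ never increases during the stage, and it starts at most $2^\Lambda$. If $|A_q|<k$, then some leader lies outside $A_q$. For that leader the integer is positive, and (6) at least halves it. This can happen in at most $m(\Lambda+1)<T_1$ sweeps.

So $|A_q|\ge k$ in the last sweep of the stage. The resulting center fits with radius $\lfloor r/2\rfloor$ on at least $k-e=|A|-2e$ members, and the next stage begins with this radius. After the last stage, the radius is zero, and $k-e>e$. □

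### 5.3 The Main Theorem

**Theorem 5.5** *Let $m\ge3$ and $D\ge2$. Given a $1$-oracle for any unknown $y\in\mathbb Z^m\cap[-D,D]^m$, a deterministic algorithm makes it halt using $(m\log D)^{O(\log^2m)}$ calls and bit operations.*

**Proof 5.5** Suppose Algorithm 1 returns an incorrect index. The center in Lemma 5.4 is a marked position of a sweep, so its coordinates are grid points. By Lemma 5.3, one more sweep follows with final level above $\theta$. This contradicts Lemma 5.2(b). Hence Algorithm 1 is a $(k+e)$-oracle.

It runs at most $mT$ sweeps and creates $(m\Lambda)^{O(\log m)}$ marks. Each mark contributes $O(K\Lambda)$ grid points, and a sweep makes at most one call per grid point. So it uses $(m\Lambda)^{O(\log m)}$ calls and bit operations.

Starting from $k=1$, we reach $k=m$ after $O(\log m)$ applications. Call the resulting oracle at $f=0$. Each nested call enlarges the range of the queries by at most $2D+1$, so $\Lambda=O(\log(mD))$ throughout. An $m$-oracle cannot name an index, so the $1$-oracle must halt. □

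**Theorem 5.6** *Feasibility of a second-order cone program with $n\ge2$ cones and binary length $L$ can be decided deterministically in $L^{O(\log^2n)}$ operations.*

**Proof 5.6** Apply Theorem 5.5 to the oracle of Lemma 5.1, with $m=2n+1$ and $\log D=\mathrm{poly}(L)$. □

## 6 Discussion

The closest earlier algorithms are the search over diagonal scalings for linear programming (OpenAI, 2026a; Li, Tang and Fang, 2026), and the quasipolynomial algorithms for mean-payoff games (OpenAI, 2026b) and $\ell_\infty$ contractions (Soleymani and Farina, 2026). From this line of work we take the plan of searching over exponents, and of strengthening a guarantee through logarithmically many levels. The latter idea also appears in Parys (2019). In those settings, a query returns information about every coordinate. We do not know how to obtain such information from a cone program. Theorem 5.5 needs only a single excluded index, chosen by an adversary.

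Several other ingredients have precedents. Skipping between scales goes back, for linear programs, to Vavasis and Ye (1996), and Allamigeon et al. (2022) locate the scales by singular values. Lemma 4.2 is a self-concordance argument in the manner of Nesterov and Nemirovskii (1994). Lemma 5.1 is a form of the basic procedure of Chubanov (2015), implemented by online gradient steps (Zinkevich, 2003). The trackers use weighted majority (Littlestone and Warmuth, 1994), and enumerate its mistakes as in Ben-David, Pál and Shalev-Shwartz (2009).

Theorem 5.6 counts arithmetic operations, and the numbers involved may have very many digits. It is not a quasipolynomial bound in the bit model. The next section shows exactly what such a bound would require.

## 7 The Complexity of Exact Convex Optimization

PosSLP is the problem of deciding whether a straight-line program, built from $1$ by addition, subtraction and multiplication, computes a positive integer.

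**Corollary 7.1** *Second-order cone feasibility and PosSLP are equivalent under deterministic quasipolynomial-time Turing reductions. In particular, one has a quasipolynomial-time algorithm in the bit model exactly when the other does.*

**Proof 7.1** In the algorithm of Theorem 5.6, represent each rational by straight-line programs for its numerator and denominator. Each comparison then takes a constant number of PosSLP queries, as in Allender et al. (2009).

The converse is the argument of Tarasov and Vyalyi (2008), which we recall to check that second-order cones suffice. Let $X$ be the computed integer. Use
$$ab=\tfrac14\big((a+b)^2-(a-b)^2\big),\qquad(a-b)^2=2a^2+2b^2-(a+b)^2$$
to write $1-X=X^+-X^-$. Here $X^\pm$ are computed from nonnegative constants by sums, nonnegative multiples and squares.

Give each gate a variable, constrained to be at least the gate's formula in the earlier variables. Each of $X^\pm$ is then the minimum of a strictly feasible second-order cone program, and so is also the attained maximum of its dual. Thus $X>0$ exactly when some primal point for $X^+$ has objective value at most that of some dual point for $X^-$. This is a second-order cone feasibility problem of polynomial size. □

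The upper bound applies to any problem with a rational second-order cone formulation of polynomial size. For example, a rational convex quadratic is an affine function plus a nonnegative rational combination of squares of rational linear forms. Hence any system of convex quadratic inequalities can be decided in $L^{O(\log^2L)}$ operations.

The same bound holds for comparing a rational threshold with the minimum of a sum of Euclidean norms under linear constraints. This includes the Fermat–Weber problem and Euclidean Steiner trees of a given topology, in any dimension.

## 8 Summary and Future Work

We have lowered the arithmetic complexity of exact second-order cone programming from exponential to quasipolynomial, and shown that the problem is equivalent to PosSLP up to quasipolynomial reductions. Two questions remain open. The first is whether the bound can be made polynomial; a polynomial version of Theorem 5.5 would suffice. The second is whether it extends to semidefinite programs. There, the weights become matrices, and knowing their eigenvalues to leading order no longer tells us how to rescale.
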